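\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LC}{\mathbf{LC}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sfs}{\mathsf s}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Small balls and persistence]{Exact small ball and persistence asymptotics for fractional Brownian motion via log-concavity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every Hurst index $H$, we find the asymptotics, up to a factor $1+o(1)$, of the probability that fractional Brownian motion stays in a narrow strip, and of the probability that it stays below a fixed level for a long time. The first has a polynomial prefactor with exponent $(2H-1)^2/(8H)$. The second is a pure power. We also construct fractional Brownian motion conditioned to stay positive. The proofs treat the conditioned processes as log-concave perturbations of Gaussian measures.
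\end{abstract}
\maketitle

\section{Introduction}

For $H\in(0,1)$, fractional Brownian motion is the continuous centered Gaussian process $B$ with
\[
B(0)=0,\qquad \E|B(t)-B(t')|^2=|t-t'|^{2H}.
\]
Two basic quantities attached to it are the \emph{small ball probability}, that $|B|$ stays below a small level, and the \emph{persistence probability}, that $B$ stays below a fixed level for a long time. For $H=1/2$ both follow from the reflection principle. For $H\neq1/2$ the process is not Markov, and to our knowledge the exact asymptotics of neither quantity has been found.

In this paper we find both. We start from a viewpoint of Wu \cite{Wu}, who regarded interacting Brownian paths as log-concave perturbations of Wiener measure. Through Caffarelli's contraction theorem \cite{Caf} and Harg\'e's inequality \cite{Har}, this gives Gaussian bounds on fluctuations that do not depend on the perturbation. A Gaussian process conditioned on a strip, or on one side of a barrier, is a perturbation of the same kind. We complement these bounds by an equally uniform estimate on the decay of correlations, which takes the place of the Markov property.

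\begin{theorem}\label{thm:ball}
For every $H\in(0,1)$ there are $\kappa_H,C_H\in(0,\infty)$ such that, as $\varepsilon\downarrow0$,
\[
\PP\Big(\sup_{0\le t\le1}|B(t)|\le\varepsilon\Big)=(C_H+o(1))\,\varepsilon^{\frac{(2H-1)^2}{8H}}\exp\big(-\kappa_H\varepsilon^{-1/H}\big).
\]
\end{theorem}

\begin{theorem}\label{thm:pers}
For every $H\in(0,1)$ there are $c_H,\delta_H\in(0,\infty)$ such that, as $T\to\infty$,
\[
\PP\Big(\sup_{0\le t\le T}B(t)\le1\Big)=c_H\,T^{-(1-H)}\big(1+O(T^{-\delta_H})\big).
\]
\end{theorem}

We do not obtain formulas for the constants $\kappa_H$, $C_H$ and $c_H$.

\subsection{Motivation and Applications}
The logarithm of the small ball probability has order $\varepsilon^{-1/H}$ by work of Shao \cite{Sha} and Monrad and Rootz\'en \cite{MR}. Li and Linde \cite{LL} proved that $-\varepsilon^{1/H}$ times this logarithm has a limit $\kappa_H\in(0,\infty)$; see also the survey \cite{LS}. This leaves a factor $\exp(o(\varepsilon^{-1/H}))$ undetermined. Chigansky and Kleptsyna \cite{CK} found the exact asymptotics for the $L^2$ norm from the eigenvalues of the covariance operator. The uniform norm has no such spectral description.

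Molchan \cite{Mol} proved that the persistence probability is $T^{-(1-H)+o(1)}$. Aurzada \cite{Aur} and Aurzada, Guillotin-Plantard and P\`ene \cite{AGP} reduced the error to logarithmic factors; see also \cite{AS}. We use Molchan's theorem only to identify the exponent in Theorem~\ref{thm:pers}.

We record two applications. The first concerns the problem of conditioning $B$ to stay positive. Aurzada, Buck and Kilian \cite{ABK} discuss this problem and solve a variant in which the conditioning is replaced by a penalization. Let $\mathbb Q_{\varepsilon,T}$ be the law of $B$ on $C([0,\infty))$, given that $B\ge-\varepsilon$ on $[0,T]$.

\begin{corollary}\label{cor:cond}
For every $H\in(0,1)$, the three weak limits
\[
\lim_{T\to\infty}\mathbb Q_{1,T},\qquad \lim_{\varepsilon\downarrow0}\mathbb Q_{\varepsilon,1},\qquad \lim_{\varepsilon\downarrow0,\ T\to\infty}\mathbb Q_{\varepsilon,T}
\]
exist. The third is the law of a nonnegative $H$-self-similar process.
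\end{corollary}

For $H=1/2$, the second limit restricted to $[0,1]$ is the Brownian meander, and the third is the three-dimensional Bessel process.

Theorem~\ref{thm:pers} is a case of Theorem~\ref{thm:stat}, which gives purely exponential asymptotics for a class of stationary Gaussian processes. The existence of the exponential rate is known in great generality \cite{FFM}. The constant in front is known in special cases, such as the Pfaffian case of \cite{FTZ}. The second application covers further processes whose exponents are, in general, unknown.

\begin{corollary}\label{cor:other}
Each of the following probabilities equals $CT^{-\theta}(1+O(T^{-\delta}))$ for some $C,\delta>0$ and $\theta\ge0$.
\begin{enumerate}[label=(\roman*)]
\item The probability that $\int_0^tB(u)\,du\le1$ for all $t\le T$.
\item The probability that $\int_0^t(t-u)^{H-1/2}dW(u)\le1$ for all $t\le T$, where $W$ is a Brownian motion and $H>0$.
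\item The probability that $v(t,0)\ge0$ for $1\le t\le T$, where $v$ solves the heat equation on $\R^d$ with white noise initial data.
\end{enumerate}
\end{corollary}

\subsection{Idea of Proofs}
A perturbation that acts separately on each time has a diagonal Hessian, which commutes with the weight $e^{\eta t}$. We combine this with the Helffer--Sj\"ostrand formula \cite{HS} and the conjugation argument of Combes and Thomas \cite{CT}. The result is exponential decay of correlations under a condition on the spectral density alone (Theorem~\ref{thm:main}). After the Lamperti transform, this proves Theorem~\ref{thm:pers}.

For the strip, the relevant spectral density is $|\xi|^{-1-2H}$, which is singular at the origin. We add a small mass to it and apply Theorem~\ref{thm:main}. The Gaussian comparison shows that the confined field has bounded variance. Its susceptibility is therefore much smaller than the inverse mass, and this allows us to remove the mass again. The removal uses a Hubbard--Stratonovich transformation, in the spirit of Bauerschmidt and Bodineau \cite{BB}. We conclude that constraints at distance $d$ have an influence of order at most $d^{-1-H/4}$, which is summable. The strip can then be exchanged for quadratic weights, one unit interval at a time. The resulting Gaussian integral is a Toeplitz determinant with a Fisher--Hartwig singularity, and this produces the prefactor in Theorem~\ref{thm:ball}.

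\subsection*{Notation}
Paths are denoted by $\phi\in C(\R)$, and $C(\R)$ carries the locally uniform topology. A functional is \emph{$\Lambda$-Lipschitz on $I$} if it depends only on $\phi|_I$ and is $\Lambda$-Lipschitz for the uniform norm on $I$. We write $\mu(F)=\int F\,d\mu$ and $\hat u(\xi)=\int e^{-it\xi}u(t)\,dt$. The spectral density of a stationary process is the Fourier transform of its covariance. Positive constants $c,C$ may change from line to line.

\section{The class $\LC(\gamma)$ and the main estimate}\label{sec:2}

The following class is modeled on the one in \cite{Wu}, with a general Gaussian reference measure.

\begin{definition}
Let $\gamma$ be a centered Gaussian measure on $C(\R)$, and let $\gamma_h$ be its translate by $h\in C(\R)$. The class $\LC(\gamma)$ is the weak closure of the set of probability measures proportional to
\begin{equation}\label{eq:LC}
\exp\Big(-\sum_{t\in\Pi}U_t(\phi(t))\Big)\gamma_h(d\phi),
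\end{equation}
where $\Pi$ is finite and each $U_t:\R\to(-\infty,\infty]$ is convex.
\end{definition}

An event $\{b_-\le\phi\le b_+\}$ is a decreasing limit of similar events involving finitely many times. If it has positive probability, conditioning on it therefore produces a member of $\LC(\gamma)$.

We use the following known facts. They pass from finite dimensions to $C(\R)$ by approximation.
\begin{itemize}
\item Every $\mu\in\LC(\gamma)$ is log-concave \cite{Bor}. So are its marginals, and $x\mapsto\log\mu(N\le x)$ is concave for every continuous convex functional $N$.
\item (Harg\'e \cite{Har}, as used in \cite{Wu}.) If $\mu\in\LC(\gamma)$ has mean $\bar\phi$ and $\Psi\ge0$ is continuous and convex, then
\begin{equation}\label{eq:Harge}
\int\Psi(\phi-\bar\phi)\,d\mu\le\int\Psi(\phi)\,d\gamma .
\end{equation}
\item (Royen \cite{Roy}, Anderson \cite{And}.) For closed symmetric convex sets, $\gamma(A\cap A')\ge\gamma(A)\gamma(A')$. Moreover, $\gamma(A)$ increases when the covariance of $\gamma$ decreases as a quadratic form.
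\item (Slepian \cite{Sle}.) If the covariance function of $\gamma$ is nonnegative, then $\gamma(\phi\ge b,\ \phi\ge b')\ge\gamma(\phi\ge b)\,\gamma(\phi\ge b')$.
\item (Helffer--Sj\"ostrand \cite{HS}.) Let $\mu=e^{-V}dx$ be a probability measure on $\R^n$, with $V$ smooth and $\nabla^2V$ bounded and uniformly positive. Put $\mathcal L=-\Delta+\nabla V\cdot\nabla$. For Lipschitz $F,G$,
\begin{equation}\label{eq:HS}
\Cov_\mu(F,G)=\mu(\nabla F\cdot u),\qquad\text{where }(\mathcal L+\nabla^2V)u=\nabla G
\end{equation}
weakly in $H^1(\mu)^n$, and $\mathcal L$ acts on each component of $u$.
\end{itemize}
The first fact also shows that a closed symmetric convex set with nonempty interior has $\gamma$-null boundary. We use this when passing indicators through weak limits.

We say that a spectral density $f>0$ satisfies $(\mathrm S_\eta)$ if it extends analytically to a neighborhood of $\{|\operatorname{Im}z|\le\eta\}$ and
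\[
|f(\xi+iy)-f(\xi)|\le\tfrac13f(\xi)\qquad\text{for all }\xi\in\R,\ |y|\le\eta .
\]
By Cauchy's estimate, this holds for some $\eta>0$ whenever $f$ is analytic in a strip and $|f(\xi+z)|\le Cf(\xi)$ for all real $\xi$ and complex $|z|\le c$.

\begin{theorem}\label{thm:main}
Let $\gamma$ be stationary, with variance $\sigma^2$ and a spectral density satisfying $(\mathrm S_\eta)$. Let $F$ be $\Lambda$-Lipschitz on $I$ and $G$ be $\Lambda'$-Lipschitz on $I'$, where $I,I'$ are compact intervals. Then every $\mu\in\LC(\gamma)$ satisfies
\[
|\Cov_\mu(F,G)|\le2\sigma^2\Lambda\Lambda'e^{-\eta\operatorname{dist}(I,I')}.
\]
\end{theorem}

\begin{proof}
By \eqref{eq:Harge}, the covariances in question pass to weak limits. We may therefore assume that $\mu$ has the form \eqref{eq:LC}, with $h=0$ after a change of variables. By further approximation, we may assume that the $U_t$ are smooth with bounded second derivatives and that $F,G$ depend only on times in $\Pi$.

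Let $r=\operatorname{dist}(I,I')$. If $r>0$, we arrange that $I'\subset(-\infty,0]$ and $I\subset[r,\infty)$, and we set $w=\operatorname{diag}(e^{\eta t})_{t\in\Pi}$. If $r=0$, we let $w$ be the identity. Let $\Sigma$ be the covariance matrix of $\gamma$ on $\Pi$, and write $|v|_\Sigma^2=v\cdot\Sigma v$. For $r>0$, a contour shift gives
\[
(w\Sigma w^{-1}-\Sigma)_{t,t'}=\frac1{2\pi}\int e^{i(t-t')\xi}\big(f(\xi+i\eta)-f(\xi)\big)\,d\xi .
\]
By $(\mathrm S_\eta)$ and Cauchy--Schwarz, $|v\cdot(w\Sigma w^{-1}-\Sigma)v'|\le\frac13|v|_\Sigma|v'|_\Sigma$. Thus $w\Sigma w^{-1}=\Sigma^{1/2}(1+R)\Sigma^{1/2}$ with $\|R\|\le\frac13$. Since $\|(1+R)^{-1}-1\|\le\frac12$, we get
\begin{equation}\label{eq:accretive}
v\cdot w\Sigma^{-1}w^{-1}v\ge\tfrac12|v|^2_{\Sigma^{-1}}\qquad\text{for all }v.
\end{equation}

Now use \eqref{eq:HS} with $\nabla^2V=\Sigma^{-1}+\operatorname{diag}(U_t'')$, and test the equation against $w^2u$. The terms coming from $\mathcal L$ and from $U_t''$ are nonnegative. By \eqref{eq:accretive},
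\[
\tfrac12\mu\big(|wu|^2_{\Sigma^{-1}}\big)\le\mu(w\nabla G\cdot wu),
\]
and hence $\mu(|wu|^2_{\Sigma^{-1}})\le4\mu(|w\nabla G|_\Sigma^2)$. It follows that
\[
|\Cov_\mu(F,G)|\le2\mu\big(|w^{-1}\nabla F|^2_\Sigma\big)^{1/2}\mu\big(|w\nabla G|^2_\Sigma\big)^{1/2}.
\]
Finally, $|v|_\Sigma\le\sigma|v|_{\ell^1}$, while $|w^{-1}\nabla F|_{\ell^1}\le\Lambda e^{-\eta r}$ and $|w\nabla G|_{\ell^1}\le\Lambda'$.
\end{proof}

The next lemma lets us apply such estimates to events.

\begin{lemma}\label{lem:smooth}
Let $\mu$ be log-concave, and let $N$ be convex and $1$-Lipschitz on $I$. Suppose that $\mu(N\le-\delta)\ge c_0$ for some $\delta,c_0>0$. Then $G=(1-\Lambda N_+)_+$ is $\Lambda$-Lipschitz on $I$, takes values in $[0,1]$, and satisfies
\[
\mu\big(|G-\one_{\{N\le0\}}|\big)\le\frac{\log(1/c_0)}{\delta\Lambda}.
\]
\end{lemma}

\begin{proof}
The function $\psi(x)=\log\mu(N\le x)$ is concave and nonpositive. Hence the left side is at most
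\[
e^{\psi(1/\Lambda)}-e^{\psi(0)}\le\psi(1/\Lambda)-\psi(0)\le\frac{\psi(0)-\psi(-\delta)}{\delta\Lambda}.\qedhere
\]
\end{proof}

\section{Fractional Brownian motion in a strip}\label{sec:3}

In Subsection~\ref{sec:3.1} we state a locality estimate and deduce Theorem~\ref{thm:ball} from it. The estimate is proved in Subsection~\ref{sec:3.2}.

\subsection{Walls and pins}\label{sec:3.1}
Put $s=H+\frac12$. Let $X$ be the constant multiple of two-sided fractional Brownian motion whose Cameron--Martin form is
\[
\cE(u)=\frac1{2\pi}\int|\xi|^{2s}|\hat u(\xi)|^2d\xi .
\]
Let $\mathbf M$ be the distribution of $x+X$ when $x$ is chosen from Lebesgue measure. This $\sigma$-finite measure is invariant under time shifts.

Fix $0<a_0\le a$. In this section, constants depend only on $H$, $a_0$ and $a$ unless stated otherwise. A \emph{system} $\sfs=(b,P)$ consists of
\begin{itemize}
\item a \emph{wall} $b:\R\to[a_0,a]\cup\{\infty\}$, which is finite only on a bounded set;
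\item a finite or cofinite set of \emph{pins} $P\subset\Z$.
\end{itemize}
The \emph{anchors} of $\sfs$ are the pins and the points where $b<\infty$. We assume that there is at least one. The system is \emph{dense} on an interval $J$ if each point of $J$ is within distance $2$ of an anchor lying in $J$.

If $P$ is finite, we set
\[
\cZ(\sfs)=\int\one_{\{|\phi|\le b\}}\prod_{k\in P}e^{-\phi(k)^2/2}\,\mathbf M(d\phi),
\]
and we let $\mu_\sfs$ be the corresponding probability measure.

If $P$ is cofinite, the form $\cE_P(u)=\cE(u)+\sum_{k\in P}u(k)^2$ is equivalent to the squared norm of the Sobolev space $W^{s,2}(\R)$. Indeed, the sampling theorem controls the frequencies $|\xi|\le1$, and the missing pins are controlled by $|u(t)-u(t')|^2\le C|t-t'|^{2H}\cE(u)$. Let $\gamma^P$ be the centered Gaussian measure with Cameron--Martin form $\cE_P$, and let $\mu_\sfs$ be $\gamma^P$ conditioned on $|\phi|\le b$. The increments of $\gamma^P$ have smaller covariance than those of $X$.

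\begin{lemma}\label{lem:apriori}
Let $\sfs$ be a system with an anchor $t_0$.
\begin{enumerate}[label=(\roman*)]
\item Suppose $P$ is finite, and let $\sfs^L$ be obtained by adding pins at all $|k|>L$. Then $\mu_{\sfs^L}\to\mu_\sfs$ weakly as $L\to\infty$.
\item We have $\Var_{\mu_\sfs}\phi(t)\le C(1+|t-t_0|)^{2H}$. For cofinite $P$, this remains true if $\cE$ is replaced by a larger form and the measure is tilted by the exponential of a linear functional.
\item We have $\mu_\sfs\big(|\phi|\le a_0/2\text{ on }[t_0-5,t_0+5]\big)\ge c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\gamma_L$ be the Gaussian measure whose only pins are at $|k|>L$. A smooth bump of height one and width of order $L$ has energy $O(L^{-2H})$. Hence $v_L=\Var_{\gamma_L}\phi(t_0)\to\infty$. Subtracting such bumps also shows that the functions $u\in C_c^\infty$ with $u(t_0)=0$ are dense in the Cameron--Martin space of $X-X(t_0)$.

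Therefore the covariance of $\gamma_L$ given $\phi(t_0)=x$ increases to that of $X-X(t_0)$. The conditional mean of $\phi(t)$ is $x+O(|x||t-t_0|^Hv_L^{-1/2})$. So these conditional laws converge weakly to the law of $x+X-X(t_0)$. The density of $\phi(t_0)$, multiplied by $\sqrt{2\pi v_L}$, increases to $1$. The weight of $\sfs$ is bounded by $\one_{\{|x|\le a\}}+e^{-x^2/2}$, so dominated convergence proves (i).

By (i), we may assume that $P$ is cofinite in the rest of the proof.

(ii) If $b(t_0)<\infty$, then $\Var\phi(t_0)\le a^2$. If $t_0$ is a pin, the law of $\phi(t_0)$ is a log-concave perturbation of a standard normal law, so its variance is at most $1$. The increment $\phi(t)-\phi(t_0)$ is bounded by \eqref{eq:Harge}. A linear tilt only translates the Gaussian reference measure, so it changes nothing in this argument.

(iii) Let $A=\{|\phi-\phi(t_0)|\le a_0/4\text{ on }[t_0-5,t_0+5]\}$. The inequalities of Royen and Anderson give $\mu_\sfs(A)\ge\gamma^P(A)\ge c$. Given $A$, the variable $\phi(t_0)$ is symmetric and log-concave, with bounded second moment. It therefore lies in $[-a_0/4,a_0/4]$ with probability at least $c$.
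\end{proof}

\begin{proposition}\label{prop:local}
Let $d\ge2$ be an integer. Let $\sfs,\sfs'$ be systems with finitely many pins, which coincide on $[-d,d]$ and are dense there. Let $F$ be either $e^{-\phi(1)^2/2}$ or the indicator of $\{|\phi|\le a\text{ on }[0,1]\}$. Then
\[
\mu_\sfs(F)\ge c\qquad\text{and}\qquad|\mu_\sfs(F)-\mu_{\sfs'}(F)|\le Cd^{-1-H/4}.
\]
\end{proposition}

We also need Widom's theorem \cite{Wid}. Let $\alpha>-\frac12$, and let $\beta$ be a positive function on the circle with H\"older continuous derivative. Then the $n\times n$ Toeplitz determinants $D_n$ with symbol $|1-e^{i\xi}|^{2\alpha}\beta(\xi)$ satisfy
\begin{equation}\label{eq:Widom}
D_n\sim E\,\mathsf G^n\,n^{\alpha^2}\qquad\text{for some }E,\mathsf G\in(0,\infty).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
Put $\alpha=\frac12-H$ and
\[
Q_{a,a_0}(T)=\mathbf M\big(|\phi|\le a\text{ on }[0,T],\ |\phi(0)|\le a_0\big).
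\]
Write $T=n+\tau$ with $n\in\mathbb N$ and $\tau\in[0,1]$. Steps 1--4 show that
\begin{equation}\label{eq:Q}
Q_{a,a_0}(T)\sim C(a,a_0)\,T^{-\alpha^2/2}e^{-\kappa T},
\end{equation}
with $C(a,a_0)>0$ and with $\kappa$ independent of $a_0$. Step 5 fixes the starting point.

\smallskip
\emph{Step 1: the reference system.} Let $\mathsf r_n$ have pins at $0,\dots,n$ and no wall. Let $y_k=X(k)+\zeta_k$, where the $\zeta_k$ are independent standard normal variables, independent of $X$. Then $(2\pi)^{-(n+1)/2}\cZ(\mathsf r_n)$ is the density of $(y_k-y_{k-1})_{k=1}^n$ at the origin. Hence $\cZ(\mathsf r_n)=(2\pi/D_n)^{1/2}$, where $D_n$ is the Toeplitz determinant with symbol
\[
|1-e^{i\xi}|^2\Big(1+\sum_{m\in\Z}|\xi+2\pi m|^{-2s}\Big)=|1-e^{i\xi}|^{2\alpha}\beta(\xi).
\]
The function $\beta$ is positive and smooth away from $0$. Near $0$ it has the form $\beta_1+|\xi|^{2s}\beta_2$ with $\beta_1,\beta_2$ smooth and $\beta_1(0)=1$. Since $2s>1$, \eqref{eq:Widom} applies, and
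\begin{equation}\label{eq:ref}
\cZ(\mathsf r_n)\sim C\,n^{-\alpha^2/2}\mathsf G^{-n/2}.
\end{equation}

\smallskip
\emph{Step 2: the two ends.} Fix an integer $M\ge3$. For $M\le j\le n-M$, define a system $\sfs_j$ as follows. Its wall equals $a_0$ at $0$, equals $a$ on $(0,j]\cup[n-M,T]$, and is infinite elsewhere. Its pins are the integers strictly between $j$ and $n-M$. Then $\cZ(\sfs_{n-M})=Q_{a,a_0}(T)$. If $b$ is the wall of $\sfs_M$, then
\begin{equation}\label{eq:caps}
\frac{\cZ(\sfs_M)}{\cZ(\mathsf r_n)}=\int\one_{\{|\phi|\le b\}}\exp\Big(\frac12\sum_{k=0}^M\big(\phi(k)^2+\phi(n-k)^2\big)\Big)\,d\mu_{\mathsf r_n}.
\end{equation}

The measure $\mu_{\mathsf r_n}$ is the law of the residual
\[
R_n(t)=X(t)-y_0-\E\big[X(t)-y_0\bigm| y_k-y_0,\ 1\le k\le n\big].
\]
By martingale convergence, $R_n(t)$ converges in $L^2$. Thus $R_n(t)$ is close in $L^2$, uniformly in large $n$, to a fixed finite combination of noise variables and increments of $X$. By time reversal, $R_n(n+t')$ is similarly close to such a combination translated by $n$. Distant increments of $X$ have covariance tending to zero.

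It follows that the pair $\big(R_n|_{[0,M]},\,R_n(n+\cdot)|_{[-M,1]}\big)$ converges in law to a pair of independent centered Gaussian processes. The convergence holds in the uniform topology, because the increments of $R_n$ are dominated by those of $X$. The integrand in \eqref{eq:caps} is bounded and almost surely continuous, jointly in the path and in $\tau$. So \eqref{eq:caps} converges, uniformly in $\tau$, to a positive continuous function of $\tau$.

\smallskip
\emph{Step 3: the bulk.} For $M\le j<n-M$, let $\sfs_j^*$ be $\sfs_j$ without the pin at $j+1$. Then
\[
\frac{\cZ(\sfs_{j+1})}{\cZ(\sfs_j)}=\frac{\mu_{\sfs_j^*}(|\phi|\le a\text{ on }[j,j+1])}{\mu_{\sfs_j^*}(e^{-\phi(j+1)^2/2})},
\]
where the denominator is omitted if $j+1=n-M$.

Put $i=n-M-j$ and translate $j$ to the origin. Within distance $\min(j,n-j)-1$, the system $\sfs_j^*$ agrees with the pattern that has wall $a$ on $(-\infty,0]\cup[i,\infty)$ and pins at $2,\dots,i-1$. The patterns for $i<i'$ agree within distance $i-1$. By Proposition~\ref{prop:local}, there are therefore numbers $\lambda_i$ and $\lambda_\infty$, depending only on $H$ and $a$, such that
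\[
\Big|\log\frac{\cZ(\sfs_{j+1})}{\cZ(\sfs_j)}-\lambda_i\Big|\le C\min(j,n-j)^{-1-H/4},\qquad|\lambda_i-\lambda_\infty|\le Ci^{-1-H/4}.
\]
Summing over $j$ gives
\[
\log Q_{a,a_0}(T)=\log\cZ(\sfs_M)+(n-2M)\lambda_\infty+\sum_{i=1}^{n-2M}(\lambda_i-\lambda_\infty)+O(M^{-H/4}).
\]
We let $n\to\infty$ and then $M\to\infty$. By Step 2, the quantity $\log Q_{a,a_0}(n+\tau)-\log\cZ(\mathsf r_n)-n\lambda_\infty$ converges uniformly to a continuous function of $\tau$. Together with \eqref{eq:ref}, this gives
\[
Q_{a,a_0}(T)\sim\chi(T)\,T^{-\alpha^2/2}e^{-\kappa T},\qquad\kappa=\tfrac12\log\mathsf G-\lambda_\infty,
\]
where $\chi$ is positive, continuous and $1$-periodic.

\smallskip
\emph{Step 4: the periodic factor is constant.} By self-similarity,
\[
Q_{a,a_0}(T)=2^{H/2}\,Q_{2^{-H/2}a,\,2^{-H/2}a_0}(T/\sqrt2).
\]
So the same asymptotics holds with a continuous $\sqrt2$-periodic function $\tilde\chi$, and necessarily with the same $\kappa$. Thus $\chi-\tilde\chi\to0$ at infinity. Given $u\in\R$, choose integers $n_j\to\infty$ that converge to $u$ modulo $\sqrt2$. Evaluating at $t+n_j$ gives $\chi(t)=\tilde\chi(t+u)$. Hence both functions are constant, and \eqref{eq:Q} follows.

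\smallskip
\emph{Step 5: the starting point.} The function
\[
p_T(x)=\PP\big(|x+X|\le a\text{ on }[0,T]\big)\big/Q_{a,a}(T)
\]
is a symmetric log-concave probability density on $[-a,a]$. In particular, $p_T(0)\ge1/(2a)$. By \eqref{eq:Q}, the integral $\int_{-a_0}^{a_0}p_T$ converges as $T\to\infty$, for each $a_0\in(0,a]$.

Let $\vartheta:\R\to[0,1]$ be smooth and supported in $[-1,1]$, with $\vartheta(0)=1$. For $|x|\le a/2$, put $h=x\vartheta-x$ and
\[
A=\{|\phi|\le a/2\text{ on }[0,1]\}\cap\{|\phi|\le a\text{ on }[0,T]\}.
\]
If $X\in A+h$, then $|x+X|\le a$ on $[0,T]$. Since $A$ is symmetric, the Cameron--Martin formula and Jensen's inequality give
\[
\PP(X\in A+h)\ge e^{-x^2\cE(\vartheta)/2}\,\PP(X\in A).
\]
Royen's inequality now yields $p_T(x)\ge c\,p_T(0)$ for $|x|\le a/2$, with $c=c(H,a)$. Hence $p_T(0)$ is bounded above. By concavity, $\log p_T$ is also Lipschitz near $0$, uniformly in $T$. Letting $T\to\infty$ and then $a_0\downarrow0$, we see that $p_T(0)$ converges to a limit in $(0,\infty)$. Therefore
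\[
\PP\big(|X|\le a\text{ on }[0,T]\big)\sim C\,T^{-\alpha^2/2}e^{-\kappa T}.
\]
Choose $a$ so that $X=aB$, and take $T=\varepsilon^{-1/H}$. Since $\alpha^2/(2H)=(2H-1)^2/(8H)$, this is the assertion. The rate $\kappa$ is positive by \cite{LL}.
\end{proof}

\subsection{The locality estimate}\label{sec:3.2}
Put $p=1+\frac32H$, so that $1+H<p<2s$. Proposition~\ref{prop:local} follows from a covariance bound for systems that are dense everywhere.

\begin{proposition}\label{prop:cov}
For each $\Lambda\ge2$ there is a function $\Theta_\Lambda:\Z\to[0,\infty)$ with
\begin{equation}\label{eq:Theta}
\sum_k(1+|k|)^p\,\Theta_\Lambda(k)\le C(\log\Lambda)^{2p+2}
\end{equation}
and the following property. Let $\sfs$ be dense on $\R$, with cofinite $P$. Let $\mu$ be $\mu_\sfs$ tilted by $\exp(\sum_jy_j\phi(j))$, where the sum is finite. Let $F$ and $G$ be $\Lambda$-Lipschitz on $[-2,2]$ and $[k-2,k+2]$, respectively. Suppose that $|F|\le1$, and that either $|G|\le1$ or $G=\phi(k)$. Then $|\Cov_\mu(F,G)|\le\Theta_\Lambda(k)$.
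\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
The lower bound follows from Lemma~\ref{lem:apriori}(iii). By that lemma and Lemma~\ref{lem:smooth}, we may replace $F$ by a $d^3$-Lipschitz functional with values in $[0,1]$, at a cost $Cd^{-3}$. By Lemma~\ref{lem:apriori}(i), it suffices to treat the systems $\sfs^L$ and $(\sfs')^L$, uniformly in large $L$.

Let $\sfs^+$ be obtained from $\sfs^L$ by pinning every integer $|k|>d$. Let $\sfs^\circ$ be obtained from $\sfs^+$ by deleting the wall outside $[-d,d]$. Both $\sfs$ and $\sfs'$ lead to the same $\sfs^\circ$, so it is enough to compare $\sfs^L$ with $\sfs^\circ$.

\smallskip
\emph{Adding the pins.} Sample $\phi$ from $\mu_{\sfs^L}$. For each of the finitely many new pins $k$, let $y_k$ be $\phi(k)$ plus an independent standard normal variable. The variable $y_k$ is centered, so Lemma~\ref{lem:apriori}(ii) gives $\E|y_k|\le C|k|^H$.

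Given $y$, the law of $\phi$ is $\mu_{\sfs^+}$ tilted by $\exp(\sum_ky_k\phi(k))$. We scale this tilt from $0$ to $1$ and apply Proposition~\ref{prop:cov} to the derivative. This gives
\[
|\mu_{\sfs^L}(F)-\mu_{\sfs^+}(F)|\le\sum_{|k|>d}\E|y_k|\,\Theta_{d^3}(k)\le Cd^{H-p}(\log d)^{2p+2}\le Cd^{-1-H/4}.
\]

\smallskip
\emph{Deleting the wall.} We delete the wall on one set $[k,k+1]\setminus[-d,d]$ at a time. All intermediate systems are dense on $\R$. Let $\mu$ be the measure after a deletion, and let $A$ be the event imposed by the deleted piece. The expectation of $F$ changes by
\[
|\mu(F\mid A)-\mu(F)|=|\Cov_\mu(F,\one_A)|/\mu(A).
\]
By Lemma~\ref{lem:apriori}(iii), we have $\mu(A)\ge c$, and Lemma~\ref{lem:smooth} applies to $A$ with $\delta=a_0/2$. For $2^m\le|k|<2^{m+1}$, we take $\Lambda=2^{3m+3}$, which is at least $d^3$. The change is then at most $C(\Lambda^{-1}+\Theta_\Lambda(k))$. By \eqref{eq:Theta}, the total change is at most
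\[
C\sum_{m:\,2^{m+1}>d}\big(2^{-2m}+2^{-pm}(m+1)^{2p+2}\big)\le Cd^{-1-H/4}.\qedhere
\]
\end{proof}

To prove Proposition~\ref{prop:cov}, we add to $|\xi|^{2s}$ a mass term that cancels its singularity.

\begin{lemma}\label{lem:mass}
There is a bounded, even, real function $g$ with $\int(1+|t|)^p|g(t)|\,dt<\infty$ and the following properties. The function $A(\xi)=|\xi|^{2s}+\hat g(\xi)^2$ is comparable to $(1+|\xi|)^{2s}$, and $1/A$ satisfies $(\mathrm S_{\eta_0})$ for some $\eta_0>0$.
\end{lemma}

\begin{proof}
Away from the origin, the inverse Fourier transform of $|\xi|^{2s}$ is a multiple of $|t|^{-1-2s}$. Let $k_0$ be its product with a smooth even function that vanishes near $0$ and equals $1$ outside $[-1,1]$. Then $A_0=|\xi|^{2s}-\hat k_0$ is the Fourier transform of a distribution supported in $[-1,1]$. It is therefore entire. It is $O((1+|\xi|)^{2s})$ on the real line. The same bound holds on horizontal strips, because $A_0$ is reproduced by convolution with the Fourier transform of a smooth cutoff.

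The function $k_1=(1-\partial_t^2)^2k_0$ lies in the convolution algebra $L^1((1+|t|)^pdt)$, because $p<2s$. Take $M$ larger than its norm, and define
\[
\hat g=\sqrt M\,(1+\xi^2)^{-1}\big(1-\hat k_1/M\big)^{1/2}.
\]
The binomial series shows that $g$ is bounded and lies in the same algebra. We have $\hat g>0$ and $A=A_0+M(1+\xi^2)^{-2}$. Hence $A$ is comparable to $(1+|\xi|)^{2s}$ on the real line and is analytic for $|\operatorname{Im}z|<1$. Cauchy's estimate gives $|A(\xi+z)-A(\xi)|\le C|z|A(\xi)$ for $|z|\le\frac14$. This implies $(\mathrm S_{\eta_0})$ for $1/A$ when $\eta_0$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cov}]
\emph{Step 1: the massive field.} For a small $\epsilon>0$, put $g_\epsilon(t)=\epsilon^{s+1}g(\epsilon t)$. The form $\cE(u)+\|g_\epsilon*u\|_2^2$ belongs to the stationary Gaussian measure $\gamma$ with spectral density $\epsilon^{-2s}/A(\xi/\epsilon)$. This density satisfies $(\mathrm S_{\eta_0\epsilon})$, and the variance of $\gamma$ is $C\epsilon^{-2H}$.

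Let $\nu$ be defined in the same way as $\mu$, with this larger form in place of $\cE$. Every linear tilt $\nu'$ of $\nu$ belongs to $\LC(\gamma)$. Since $\sfs$ is dense, Lemma~\ref{lem:apriori}(ii) gives $\Var_{\nu'}\phi(t)\le C$, uniformly in $t$ and $\epsilon$. Combining this with Theorem~\ref{thm:main}, we obtain
\[
|\Cov_{\nu'}(\phi(t),\phi(t'))|\le D(t-t'),\qquad D(t)=C\min\big(1,\epsilon^{-2H}e^{-\eta_0\epsilon|t|}\big).
\]
Consider the algebra norm $\|u\|=\int(1+\epsilon|t|)^p|u(t)|\,dt$. Then $\|g_\epsilon\|\le C\epsilon^s$ and $\|D\|\le C\epsilon^{-1}|\log\epsilon|^{p+1}$. Hence the kernel $K=|g_\epsilon|*D*|g_\epsilon|$ satisfies
\[
\|K\|\le C\epsilon^{2H}|\log\epsilon|^{p+1}.
\]
We now fix $\epsilon$ so that $\|K\|\le\frac12$.

Put $D_\Lambda(t)=C\min(1,\Lambda e^{-\eta_0\epsilon|t|})$, with $C$ large. The same two bounds give
\begin{equation}\label{eq:base}
\begin{gathered}
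|\Cov_{\nu'}(F,\phi(t))|\le D_\Lambda(t),\qquad|\Cov_{\nu'}(G,\phi(t))|\le D_\Lambda(t-k),\\
|\Cov_{\nu'}(F,G)|\le D_{\Lambda^2}(k).
\end{gathered}
\end{equation}

\smallskip
\emph{Step 2: removing the mass.} Let $\mathcal I_N$ be the set of dyadic intervals of length $2^{-N}$ in $[-N,N]$. Let $\mathsf Q_N$ be the orthogonal projection of $L^2(\R)$ onto the span of their indicators. For $I\in\mathcal I_N$, put $\ell_I(\phi)=|I|^{-1/2}\int_Ig_\epsilon*\phi$, and define
\[
\mu_N\propto\exp\Big(\frac12\sum_{I\in\mathcal I_N}\ell_I^2\Big)\,\nu .
\]
The Gaussian part of $\mu_N$ has the form $\cE_P(u)+\|(1-\mathsf Q_N)(g_\epsilon*u)\|_2^2$. These forms are uniformly coercive on $W^{s,2}$ and converge strongly to $\cE_P$. Hence the Gaussian means and covariances converge, and $\mu_N\to\mu$ weakly. By \eqref{eq:Harge}, also $\Cov_{\mu_N}(F,G)\to\Cov_\mu(F,G)$.

For $\omega\in\R^{\mathcal I_N}$, let $\nu_\omega\propto e^{\omega\cdot\ell}\nu$. Then $\mu_N=\int\nu_\omega\,\rho(d\omega)$, where
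\[
\rho\propto e^{-V}d\omega,\qquad V(\omega)=\tfrac12|\omega|^2-\log\nu(e^{\omega\cdot\ell}).
\]
We have $\nabla^2V=1-\Cov_{\nu_\omega}(\ell,\ell)$. The entries of this covariance matrix are bounded in absolute value by
\[
K_N(I,J)=|I|^{-1}\int_I\int_JK(t-t')\,dt\,dt'.
\]
The matrix $K_N$ is symmetric, with row sums at most $\frac12$. So \eqref{eq:HS} applies to $\rho$.

Let $\tilde F(\omega)=\nu_\omega(F)$ and $\tilde G(\omega)=\nu_\omega(G)$, and put $\psi_j(t)=(|g_\epsilon|*D_\Lambda)(t-j)$. Since $\partial_I\tilde F=\Cov_{\nu_\omega}(F,\ell_I)$, the bounds \eqref{eq:base} give
\[
|\partial_I\tilde F|\le|I|^{-1/2}\int_I\psi_0,\qquad|\partial_I\tilde G|\le|I|^{-1/2}\int_I\psi_k .
\]
The equation in \eqref{eq:HS} can be written as
\[
u=(\mathcal L+1)^{-1}\big(\nabla\tilde G+\Cov_{\nu_\omega}(\ell,\ell)\,u\big).
\]
The operator $(\mathcal L+1)^{-1}$ acts on each component, and it is a contraction on both $L^2(\rho)$ and $L^\infty(\rho)$. Iterating the equation, we obtain
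\[
|\Cov_\rho(\tilde F,\tilde G)|\le\sum_{n\ge0}\big\langle\mathsf Q_N\psi_0,\,(\mathsf Q_NK\mathsf Q_N)^n\psi_k\big\rangle_{L^2(\R)},
\]
where $K$ acts by convolution.

Finally, $\Cov_{\mu_N}(F,G)=\int\Cov_{\nu_\omega}(F,G)\,d\rho+\Cov_\rho(\tilde F,\tilde G)$. Letting $N\to\infty$, we obtain the asserted bound with
\[
\Theta_\Lambda=D_{\Lambda^2}+\sum_{n\ge0}D_\Lambda*|g_\epsilon|*K^{*n}*|g_\epsilon|*D_\Lambda .
\]
We have $\|K\|\le\frac12$ and $\|D_\Lambda\|\le C(\log\Lambda)^{p+1}$, so $\|\Theta_\Lambda\|\le C(\log\Lambda)^{2p+2}$. The values of $D_\Lambda$ at points within distance one are comparable, and hence so are those of $\Theta_\Lambda$. This gives \eqref{eq:Theta}.
\end{proof}

\section{Persistence and other examples}\label{sec:4}

In this section, $Y$ is a continuous centered stationary Gaussian process with law $\gamma$. We assume that its covariance function is nonnegative, and that its spectral density satisfies $(\mathrm S_\eta)$ for some $\eta>0$.

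\begin{theorem}\label{thm:stat}
For every $\ell\in\R$ there is $\theta\ge0$ with the following property. Let $b:\R\to[-\infty,\infty)$ be bounded above, with $b(t)=\ell+O(e^{-ct})$ as $t\to+\infty$. Suppose that
\[
q(T)=\PP\big(Y\ge b\text{ on }(-\infty,T]\big)
\]
is positive for every $T$. Then there are $C_*,\delta>0$ such that $q(T)=C_*e^{-\theta T}(1+O(e^{-\delta T}))$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:pers} and Corollary~\ref{cor:other}]
The Lamperti transform $Y(t)=e^{-Ht}B(e^t)$ is stationary. Its covariance is $\cosh(Ht)-\frac12(2\sinh(|t|/2))^{2H}$, which is nonnegative. The beta integral and the reflection formula give its spectral density (compare \cite{NP}):
\[
f_H(\xi)=\pi^{-1}\Gamma(2H+1)\sin(\pi H)\cosh(\pi\xi)\,\Gamma(i\xi-H)\,\Gamma(-i\xi-H).
\]
By Stirling's formula, $|f_H(z)|$ is comparable to $(1+|z|)^{-1-2H}$ for $|\operatorname{Im}z|\le\frac12\min(H,1-H)$. So $(\mathrm S_\eta)$ holds for some $\eta>0$.

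By symmetry, the probability in Theorem~\ref{thm:pers} is $q(\log T)$ for the barrier $b(t)=-e^{-Ht}$. Theorem~\ref{thm:stat} applies with $\ell=0$, and $\theta=1-H$ by \cite{Mol}.

The three processes in Corollary~\ref{cor:other} are self-similar, with nonnegative covariances. Up to constants, their Lamperti transforms have the spectral densities
\[
\frac{f_H(\xi)}{(1+H)^2+\xi^2},\qquad\frac{\Gamma(\frac12+i\xi)\Gamma(\frac12-i\xi)}{\Gamma(1+H+i\xi)\Gamma(1+H-i\xi)},\qquad\Gamma(\tfrac d4+i\xi)\Gamma(\tfrac d4-i\xi).
\]
Each satisfies $(\mathrm S_\eta)$ for some $\eta>0$, again by Stirling's formula. In (i) and (ii) we use the barriers $-e^{-(1+H)t}$ and $-e^{-Ht}$. In (iii) we use the barrier that equals $0$ on $[0,\infty)$ and $-\infty$ elsewhere.
\end{proof}

To prove Theorem~\ref{thm:stat}, we need the one-sided analogue of Proposition~\ref{prop:local}. Write $\mu_b=\gamma(\,\cdot\mid\phi\ge b)$. Let $b^d$ equal $b$ on $(-d,d)$ and $-\infty$ elsewhere.

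\begin{lemma}\label{lem:onesided}
Let $b\le M$ satisfy $\gamma(\phi\ge b)>0$, and let $d\ge0$. If $F$ is $\Lambda$-Lipschitz on $[-L,L]$, then
\[
|\mu_b(F)-\mu_{b^d}(F)|\le C\Lambda e^{-cd}.
\]
If instead $F$ is the indicator of $\{\phi\ge b'\text{ on }I\}$, with $I\subset[-1,1]$ and $b'\le M$, then $\mu_b(F)\ge c$ and the difference is at most $Ce^{-cd}$. The constants depend only on $\gamma$, $M$ and $L$.
\end{lemma}

\begin{proof}
The spectral density is positive, so $\gamma$ has full support on compact intervals. Let $\mu$ be any measure obtained by conditioning $\gamma$ to lie above a barrier. By Slepian's inequality, for every interval $J$ of length at most $2$,
\[
\mu(\phi\ge M+1\text{ on }J)\ge\gamma(\phi\ge M+1\text{ on }J)\ge c .
\]
So the events defined by barriers at most $M$ on such intervals have $\mu$-probability at least $c$. Lemma~\ref{lem:smooth} applies to them with $\delta=1$.

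We pass from $b^d$ to $b$ by adding the barrier on one unit interval at a time. Let $A$ be the event added at distance $k$, and let $\mu$ be the current measure. The expectation of $F$ changes by $\Cov_\mu(F,\one_A)/\mu(A)$. Theorem~\ref{thm:main} gives $\Var_\mu F\le C\Lambda^2$. Replace $\one_A$ by the $\Lambda'$-Lipschitz functional from Lemma~\ref{lem:smooth}, and apply Theorem~\ref{thm:main} again. This gives
\[
|\Cov_\mu(F,\one_A)|\le C\Lambda\big((\Lambda')^{-1/2}+\Lambda'e^{-\eta k}\big).
\]
We take $\Lambda'=e^{\eta k/2}$ and sum over the intervals. The intermediate measures converge to $\mu_b$ in total variation, with densities bounded with respect to $\gamma$. This proves the first claim.

For an indicator $F$, Lemma~\ref{lem:smooth} and the first claim bound the difference by $C(\Lambda^{-1}+\Lambda e^{-cd})$. We take $\Lambda=e^{cd/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stat}]
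For $\tau\in[0,1]$, let
\[
r_d(\tau)=\PP\big(Y\ge\ell\text{ on }[0,\tau]\bigm|Y\ge\ell\text{ on }(-d,0]\big).
\]
By Lemma~\ref{lem:onesided}, $r_d(\tau)=r(\tau)+O(e^{-cd})$ for some $r(\tau)\ge c$, uniformly in $\tau$.

The ratio $q(T+\tau)/q(T)$ is a conditional probability. By Lemma~\ref{lem:onesided}, centered at $T$, deleting the barrier on $(-\infty,T/2]$ changes it by $O(e^{-cT})$. On $(T/2,T+\tau]$, the barrier is within $O(e^{-cT})$ of $\ell$.

For an interval $J$, the function $\psi(x)=\log\PP(Y\ge\ell+x\text{ on }J)$ is concave and nonpositive. Slepian's inequality gives $\psi(1)\ge-C(1+|J|)$. Hence $\psi$ is $C(1+|J|)$-Lipschitz on $[-\frac12,\frac12]$. Replacing $b$ by $\ell$ therefore changes the logarithms of the numerator and denominator by $O(Te^{-cT})$. We conclude that
\[
\log q(T+\tau)-\log q(T)=\log r(\tau)+O(e^{-\delta T}),\qquad\text{uniformly in }\tau\in[0,1].
\]
This shows that $r(\tau+\tau')=r(\tau)r(\tau')$ whenever $\tau+\tau'\le1$. Since $r$ is nonincreasing, $r(\tau)=e^{-\theta\tau}$ for some $\theta\ge0$. The increments of $\log q(T)+\theta T$ over steps of length at most one are thus $O(e^{-\delta T})$. Summing them proves the theorem.
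\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cond}]
Under $\mathbb Q_{\varepsilon,T}$, the Lamperti transform $Y$ has law $\mu_b$, where $b(t)=-\varepsilon e^{-Ht}$ for $t\le\log T$ and $b(t)=-\infty$ afterwards.

Fix $d$. In each of the three limits, the event $\{\phi\ge b^d\}$ is either eventually constant, or decreases to an event $\{\phi\ge0\text{ on }J\}$ of positive probability. So $\mu_{b^d}$ converges in total variation. By Lemma~\ref{lem:onesided}, the restrictions of $\mu_b$ to any compact interval are then Cauchy in the bounded Lipschitz metric. Hence $\mu_b$ converges weakly.

In the third case, the limit equals $\lim_{d,d'\to\infty}\gamma(\,\cdot\mid\phi\ge0\text{ on }(-d,d'))$. This measure is stationary and is supported on nonnegative paths, so its inverse Lamperti transform is nonnegative and $H$-self-similar.

It remains to control $B$ near time zero. We translate any given time to the origin and apply Lemma~\ref{lem:onesided} with $d=0$ and $F=\phi(0)$. This shows that the mean of $\mu_b$ is bounded, uniformly in time, $\varepsilon$ and $T$. The comparison \eqref{eq:Harge} then gives $\mu_b(\sup_{[k,k+1]}|\phi|)\le C$ for all $k$. Therefore
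\[
\E_{\mathbb Q_{\varepsilon,T}}\sup_{0\le t\le e^{-k}}|B(t)|\le Ce^{-Hk}.
\]
Together with the convergence on compact subsets of $(0,\infty)$, this proves weak convergence in $C([0,\infty))$.
\end{proof}

\end{document}
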